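\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\A}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Global well-posedness up to the critical exponents]
{Global well-posedness for the 1D mass-subcritical nonlinear Schr\"odinger equation in $L^p$ up to the critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

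\begin{abstract}
We prove that the defocusing equation $iu_t+u_{xx}=|u|^{\A-1}u$, $4\le\A<5$, is globally well posed for data of any size in $L^p(\R)$, $\frac{\A-1}{2}\le p\le\frac{\A-1}{\A-3}$, and in the scaling-critical Fourier--Lebesgue space. Both endpoints are critical, and no conserved quantity is known at these regularities. For the focusing equation, and for $3\le\A<4$, we obtain an explicit subcritical range, which is $3/2\le p\le3$ in the cubic case. The proof uses neither integrability nor a splitting of the data. It rests on a Galilean invariant quartic functional, which we show to be almost conserved by means of interaction Morawetz identities.
\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem
\begin{equation}\label{NLS}
iu_t+u_{xx}=\mu|u|^{\A-1}u,\qquad u|_{t=0}=\phi,
\end{equation}
on the line, where $3\le\A<5$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). By a theorem of Y.~Tsutsumi \cite{Ts}, it is globally well posed in $L^2$: the local existence time depends only on the mass, and the mass is conserved. We ask how much of this theorem survives in $L^p$. There are two obstacles. The mass is infinite in general, and the group $U(t)\triangleq e^{it\pa_x^2}$ is unbounded on $L^p$ for $p\ne2$. Zhou \cite{Zhou} removed the second obstacle by following the twisted variable $U(-t)u(t)$ in place of $u(t)$. As in \cite{Hy3}, for a Banach space $E$ we write
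\[
C_{\mathfrak S}(I;E)\triangleq\{u\,|\,U(-t)u(t)\in C(I;E)\}.
\]
We also use the Fourier--Lebesgue spaces $\hat L^p$, with norm $\|\hat\phi\|_{L^{p'}}$. They are preserved by $U(t)$, and $L^p\subset\hat L^p$ for $p\le2$.

\begin{defn}\label{def}
Let $E=L^p$ or $\hat L^p$, and let $q=\min(p,p')$. We call \eqref{NLS} globally well posed in $E$ if the following holds for every $T>0$. For each $\phi\in E$, the equation
\begin{equation}\label{IE}
u(t)=U(t)\phi-i\mu\int_0^tU(t-\tau)|u|^{\A-1}u(\tau)\,d\tau
\end{equation}
has exactly one solution in $L^{3q}([-T,T]\times\R)$, and $\phi\mapsto u$ is a locally Lipschitz map from $E$ to $C_{\mathfrak S}([-T,T];E)\cap L^{3q}([-T,T]\times\R)$.
\end{defn}

Two exponents limit such a theory:
\[
p_c\triangleq\frac{\A-1}{2},\qquad p_c'=\frac{\A-1}{\A-3}.
\]
The norms of $L^{p_c}$ and $\hat L^{p_c}$ are invariant under the scaling of \eqref{NLS}. The exponent $p_c'$ is critical for slowly decaying data that focus at a later time.

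For the cubic equation, local well-posedness in $L^p$ is due to Zhou \cite{Zhou} for $1<p<2$ and to Hyakuna \cite{Hy2} for $2<p<4$. Hyakuna \cite{Hy1,Hy3} proved global well-posedness for $9/5<p<13/6$ by the splitting argument of Vargas and Vega \cite{VV}. That argument also applies to other powers and to $\hat L^p$ when $p$ is close to $2$; see \cite{Gr,HT,Hy1}, and \cite{BDS} for inhomogeneous equations. For $\A=3$, complete integrability gives global results in almost critical spaces \cite{HKV,OW}, and there are now global results for classes of continuous non-decaying data \cite{KWXZ,Kl}. For $\A>3$ integrability is not available. In critical spaces below $L^2$ there is a theory of small data and of minimal non-scattering solutions \cite{Ma}. The large data results known to us assume an a priori bound on the critical norm \cite{KMMV}, or treat localized radial data in higher dimensions \cite{BDSW,SW}.

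Our main result covers the whole interval $[p_c,p_c']$, with no assumption of smallness, symmetry or localization.

\begin{thm}\label{main}
Let $\mu=1$ and $4\le\A<5$. Then \eqref{NLS} is globally well posed in $L^p$ for
\[
\frac{\A-1}{2}\le p\le\frac{\A-1}{\A-3},
\]
and in $\hat L^p$ for $p_c\le p\le2$. Moreover, if $\phi\in\hat L^p$ with $p_c\le p<2$, then
\begin{equation}\label{decay}
\iint_{\R^2}\min\bigl(|u|^8,|u|^{3p}\bigr)\,dx\,dt<\infty.
\end{equation}
\end{thm}

The same proof gives the following for lower powers and for the focusing sign.

\begin{thm}\label{second}
Let $3\le\A<5$ and $3/2\le p\le3$. Assume either that $\mu=1$ and $\A\le4$, or that $\mu=-1$ and
\begin{equation}\label{foc}
\Bigl|1-\frac2p\Bigr|\le\frac{2(5-\A)}{\A^2-1}.
\end{equation}
Then \eqref{NLS} is globally well posed in $L^p$, and also in $\hat L^p$ if $p\le2$.
\end{thm}

The range in Theorem \ref{main} is optimal in the following sense.

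\begin{prop}\label{sharp}
Let $4\le\A<5$ and $T>0$. For $\phi\in L^2$ put $\Phi(\phi)\triangleq U(-T)u(T)$.
\begin{enumerate}
\item If $p\in[1,\infty]\setminus[p_c,p_c']$, there are $c>0$ and nonzero Schwartz functions $\phi_n\to0$ in $L^p$ with $\|\Phi(\phi_n)-\phi_n\|_{L^p}\ge c\|\phi_n\|_{L^p}$.
\item If $\mu=1$ and $p_c'<p\le\A+1$, there are $\phi_n\in H^1$ with $\|\phi_n\|_{L^p}\to0$ and $\|\Phi(\phi_n)\|_{L^p}\to\infty$.
\end{enumerate}
\end{prop}

\begin{rem}
\begin{enumerate}
\item For $\A=3$, Theorem \ref{second} gives $3/2\le p\le3$ for both signs. This contains the range of \cite{Hy3}.
\item We do not reach the critical exponents when $\mu=-1$ or $\A<4$. We also do not prove scattering, since \eqref{decay} is weaker than a global $L^{3p_c}$ bound where $|u|$ is small.
\end{enumerate}
\end{rem}

In place of the mass we use a functional
\[
Q(u)\sim\iint\jb{\xi-\xi'}^{-2\sigma}|\hat u(\xi)|^2|\hat u(\xi')|^2\,d\xi\,d\xi',\qquad\sigma=\frac2q-1.
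\]
It is finite on $\hat L^q$, and scaling makes it small even when $q=p_c$. The task is to show that it stays small. We control its increments by space-time $L^2$ norms of differences of the products $u(x+r)\overline{u(x)}$. These norms are in turn controlled by Morawetz identities whose action is bounded by $Q$.

Those identities are finite difference versions of the ones of Planchon--Vega \cite{PV} and Colliander--Grillakis--Tzirakis \cite{CGT}; for free waves see Ozawa--Tsutsumi \cite{OT}. The idea of proving localized mass bounds and translated bilinear bounds together, for all time and using the defocusing sign, is due to Ifrim and Tataru \cite{IT}, who treat cubic equations; see also \cite{IMT}. They rely on multilinear normal forms, which are not available for a general power. The new ingredients here are a treatment of large amplitudes at the critical scaling (Proposition \ref{high}) and a telescoping argument over spatial scales that replaces the normal form (Proposition \ref{low}).

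Section 2 introduces the function spaces and the functional $Q$, and proves the nonlinear estimates. Section 3 contains the a priori estimate and the proofs of the results above.

\textbf{Notations.}
\begin{enumerate}
\item $p'$ is the conjugate exponent, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\jb\xi=(1+\xi^2)^{1/2}$, and $\delta_hf=f(\cdot+h)-f$.
\item $\|\cdot\|_s$ is the $L^s$ norm in $(t,x)$ on the time interval under consideration. Sums over $\ell$ or $\ell'$ run over integer powers of $2$.
\item We put $a=\A-1$ and fix $q$ with $\max(3/2,a/2)\le q<2$. We write
\[
\sigma=\frac2q-1,\qquad\sigma_c=\frac4a-1,\qquad\nu=\frac a2-1,
\]
so that $0<\sigma\le\min(1/3,\sigma_c)$ and $0\le\nu<1$. Implicit constants may depend on $\A$ and $q$.
\end{enumerate}
By the symmetry $u(t)\mapsto\overline{u(-t)}$ it suffices to treat $t\ge0$.

\section{Function spaces and key estimates}
\subsection{Function spaces}
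This subsection reduces well-posedness to a bound in $L^{3q}$. It is valid for $q=2$ as well.

\begin{defn}
Let $J\subset[0,\infty)$ be a compact interval and $E\in\{\hat L^q,L^q,L^{q'}\}$. The space $Z_E(J)$ consists of the $u\in C_{\mathfrak S}(J;E)$ with finite norm
\[
\|u\|_{Z_E}\triangleq\sup_{t\in J}\|U(-t)u(t)\|_E+
\begin{cases}
\|u\|_{3q},&E=\hat L^q,\\
\|u\|_{3q}+\|t^{1/2-1/q'}u\|_{3q'},&E=L^q,\\
\|t^{1/2-1/q}u\|_{3q},&E=L^{q'}.
\end{cases}
\]
For potentials we use $\W(J)\triangleq L^{3/2}(J\times\R)+L^{(3q)'}(J;L^{3q/2})$.
\end{defn}

In all cases $Z_E(J)\subset L^{3q}(J\times\R)$. Since $|u|^a\le|u|^{2q}+|u|^2$, we have
\begin{equation}\label{pot}
\||u|^a\|_{\W(J)}\le\|u\|_{3q}^{2q}+|J|^{1/q'}\|u\|_{3q}^2.
\end{equation}
We recall the Fefferman--Stein estimate (\cite{Fe}; see also \cite{Gr,HT}):
\begin{equation}\label{FS}
\|U(t)f\|_{L^{3\kappa}(\R^2)}\lesssim\|f\|_{\hat L^\kappa},\qquad 4/3<\kappa<\infty.
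\end{equation}
To pass between $L^{\kappa'}$ and $\hat L^\kappa$ we use the pseudo-conformal transformation, which plays the role of the factorization of $U(t)$ in \cite{Hy2,Hy3}:
\begin{equation}\label{PC}
u(t,x)=t^{-1/2}e^{ix^2/4t}v(s,y),\qquad s=-1/t,\quad y=x/t.
\end{equation}
It satisfies $iu_t+u_{xx}=t^{-5/2}e^{ix^2/4t}(iv_s+v_{yy})$. By the formula for the kernel of $U(t)$, the Fourier transform of $U(-s)v(s)$ is a fixed multiple of $[U(-t)u(t)](-2\xi)$. Hence
\begin{equation}\label{PCnorm}
\|v(s)\|_{\hat L^\kappa}=c_\kappa\|U(-t)u(t)\|_{L^{\kappa'}},\qquad\|v\|_{3\kappa}=\|t^{1/2-1/\kappa}u\|_{3\kappa}.
\end{equation}

\begin{lem}\label{lin}
Let $J=[t_0,t_1]$. Then $\|U(t)\phi\|_{Z_E}\lesssim\|\phi\|_E$. For $X=Z_E(J)$ and for $X=L^{3q}(J\times\R)$,
\[
\Bigl\|\int_{t_0}^tU(t-\tau)(Wu)(\tau)\,d\tau\Bigr\|_X\lesssim\|W\|_{\W(J)}\|u\|_X.
\]
\end{lem}

\begin{proof}
Let $\kappa\in\{q,q'\}$, and allow $t_0=-\infty$ for the moment. By \eqref{FS}, its dual, and the Christ--Kiselev lemma \cite{CK}, the Duhamel operator maps $L^{(3\kappa')'}_{t,x}$ to $L^\infty_t\hat L^\kappa\cap L^{3\kappa}_{t,x}$. For $\kappa=q$ it maps $L^1_tL^q_x$ to the same space, by the Hausdorff--Young and Minkowski inequalities. The twisted integral is continuous in $t$ up to $t_0$, because the time exponents of the sources are finite.

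Write $W=W_1+W_2$ according to the definition of $\W$. H\"older's inequality gives
\begin{gather*}
\|W_1u\|_{(3\kappa')'}\le\|W_1\|_{3/2}\|u\|_{3\kappa},\qquad
\|W_2u\|_{L^1_tL^q_x}\le\|W_2\|_{L^{(3q)'}_tL^{3q/2}_x}\|u\|_{3q},\\
\|W_2u\|_{(3q)'}\le\|W_2\|_{L^{(3q)'}_tL^{3q/2}_x}\|u\|_{L^\infty_tL^{q'}_x}.
\end{gather*}
As $\hat L^{q'}\subset L^{q'}$, this proves the estimate for $X=L^{3q}$ and for $X=L^\infty_t\hat L^\kappa\cap L^{3\kappa}$. The remaining cases follow from \eqref{PCnorm} and $L^q\subset\hat L^q$. Indeed, \eqref{PC} replaces $W(t,x)$ by $t^2W(t,ty)$, which preserves both norms in the definition of $\W$.
\end{proof}

\begin{cor}\label{diff}
Let $u,\tilde u$ solve \eqref{IE} on $[0,T]$ with data $\phi,\tilde\phi\in E$, and let $\|u\|_{3q},\|\tilde u\|_{3q}\le A$. Then $u,\tilde u\in Z_E([0,T])$ and $\|u-\tilde u\|_{Z_E}\le C(A,T)\|\phi-\tilde\phi\|_E$.
\end{cor}

\begin{proof}
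The difference solves a linear equation with a complex potential $W$ such that $|W|\lesssim|u|^a+|\tilde u|^a$. By \eqref{pot}, we can divide $[0,T]$ into at most $C(A,T)$ intervals on which $\|W\|_{\W}$ is small. On each of them, Lemma \ref{lin} shows that the linear equation has a solution in $Z_E$, bounded in terms of its data, and at most one solution in $L^{3q}$. Iteration gives the estimate. Comparing with the zero solution gives $u,\tilde u\in Z_E$.
\end{proof}

\subsection{A quartic functional}
For $u\in L^2$ let
\[
\rho_h(x)\triangleq u(x+h)\overline{u(x)},\qquad\rho\triangleq\rho_0=|u|^2.
\]
For $k\in L^1$ and real $\psi\in L^\infty$ define
\begin{equation}\label{B}
B(k,\psi)\triangleq\iiint k(h)\psi(x-y)\rho_h(x)\overline{\rho_h(y)}\,dx\,dy\,dh.
\end{equation}
Put $\tilde k(\xi)=\hat k(-\xi)$. The identity
\begin{equation}\label{swap}
\rho_h(y+r)\overline{\rho_h(y)}=\rho_r(y+h)\overline{\rho_r(y)}
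\end{equation}
and Plancherel's theorem give a second expression,
\begin{equation}\label{BF}
B(k,\psi)=\frac1{2\pi}\iint\psi(r)\tilde k(\xi)|\hat\rho_r(\xi)|^2\,d\xi\,dr.
\end{equation}
We use the weights $\psi=1$ and $\psi_r\triangleq\frac12\sgn(\cdot-r)$, and the kernels
\begin{align*}
k^0_\eta(h)&\triangleq(1-|h|/\eta)_+,&\tilde k^0_\eta(\xi)&=\frac{2(1-\cos\eta\xi)}{\eta\xi^2},\\
k^1_\eta(h)&\triangleq-i\sgn(h)1_{|h|<\eta},&\tilde k^1_\eta(\xi)&=\frac{2(1-\cos\eta\xi)}{\xi}.
\end{align*}
Let $d\gamma\triangleq\eta^{2\sigma-2}d\eta$ on $(0,1)$. Since $0<\sigma<1/2$, a change of variables gives
\begin{equation}\label{symb}
\begin{gathered}
\int(1-\cos\eta\xi)\,d\gamma\sim\min(\xi^2,|\xi|^{1-2\sigma}),\\
\omega(\xi)\triangleq\int\tilde k^0_\eta(\xi)\,d\gamma\sim\jb\xi^{-2\sigma},\qquad\int|\tilde k^1_\eta(\xi)|\,d\gamma\lesssim\jb\xi^{-2\sigma}.
\end{gathered}
\end{equation}
We define
\begin{equation}\label{Q}
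Q(u)\triangleq\int B(k^0_\eta,1)\,d\gamma=\frac1{4\pi^2}\iint\omega(\xi-\xi')|\hat u(\xi)|^2|\hat u(\xi')|^2\,d\xi\,d\xi'.
\end{equation}
Thus $Q(u)\sim\int\|\rho_r\|_{H^{-\sigma}}^2dr$. By the Hardy--Littlewood--Sobolev inequality, the last expression in \eqref{Q} is continuous on $\hat L^q$ as well as on $L^2$, and
\begin{equation}\label{HLS}
Q(u)\lesssim\|u\|_{\hat L^q}^4\lesssim\|u\|_{L^q}^4.
\end{equation}

\begin{lem}\label{Qlem}
For $f,g,u\in L^2$, $0<\eta\le1$, and real $\chi$ of bounded variation,
\begin{gather}
\int\|f(\cdot+r)\bar g\|_{H^{-\sigma}}^2\,dr\lesssim Q(f)^{1/2}Q(g)^{1/2},\label{mixed}\\
\int_{|h|\le\eta}\Bigl|\int\chi\rho_h\,dx\Bigr|^2dh\lesssim\eta^{1-2\sigma}(\sup|\chi|+\operatorname{Var}\chi)^2Q(u).\label{BV}
\end{gather}
\end{lem}

\begin{proof}
The left side of \eqref{mixed} is a multiple of $\iint\jb{\xi-\xi'}^{-2\sigma}|\hat f(\xi)|^2|\hat g(\xi')|^2$. The kernel is positive definite, so \eqref{mixed} follows from the Cauchy--Schwarz inequality.

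By Minkowski's inequality, it suffices to prove \eqref{BV} when $\chi$ is the indicator of a half-line or of $\R$. Then so is $\chi_r\triangleq\chi\,\chi(\cdot+r)$. By \eqref{swap}, the left side of \eqref{BV} is at most
\[
2\int k^0_{2\eta}(h)\Bigl|\int\chi\rho_h\,dx\Bigr|^2dh=2\int\bigl\langle\tilde k^0_{2\eta}(-i\pa_x)\rho_r,\chi_r\rho_r\bigr\rangle_{L^2}\,dr.
\]
We have $\tilde k^0_{2\eta}\lesssim\eta\jb{\eta\xi}^{-2}\le\eta^{1-2\sigma}\jb\xi^{-2\sigma}$. Multiplication by the indicator of a half-line is bounded on $H^s$ for $|s|<1/2$ \cite{St}. These two facts give \eqref{BV}.
\end{proof}

\subsection{Space-time estimates}
In the rest of this section we assume that $u\in C([0,T];H^2\setminus\{0\})$ and
\begin{equation}\label{boot}
Q(u(t))\le\ep^2\qquad(0\le t\le T).
\end{equation}
The equation is not used. We define
\[
d(h)\triangleq\sup_{r\in\R}\|\delta_h\rho_r\|_2,\qquad\D\triangleq\int d(\eta)^2\,d\gamma.
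\]
Here $\D<\infty$, because $d(h)=O(|h|)$. The function $d$ is even and subadditive. Hence $d(\eta)^2\le\frac4\eta\int_0^\eta d^2\le4\eta^{1-2\sigma}\D$ for $\eta\le1$, and therefore
\begin{equation}\label{d}
d(h)^2\lesssim\max(|h|^{1-2\sigma},h^2)\,\D.
\end{equation}
By \eqref{symb} we also have
\begin{equation}\label{DF}
\int_0^T\!\!\int\min(\xi^2,|\xi|^{1-2\sigma})|\hat\rho(t,\xi)|^2\,d\xi\,dt\lesssim\D.
\end{equation}

Let $K(x)=c\jb x^{-4}$ with $\int K=1$, and $K_\ell=\ell^{-1}K(\cdot/\ell)$. We introduce the local averages
\[
n_{\ell,h}\triangleq K_\ell*\rho_h,\qquad n_\ell\triangleq K_\ell*\rho>0.
\]
By the choice of $K$, we have $n_{2\ell}\sim n_\ell$ and $|\pa_xn_\ell|\lesssim n_\ell/\ell$. For $|h|\le\ell$ we have $n_\ell(x+h)\sim n_\ell(x)$, and so $|n_{\ell,h}|\lesssim n_\ell$. Minkowski's inequality and \eqref{d} give
\begin{equation}\label{avg}
\ell^{-1}\|\rho_h-n_{\ell,h}\|_2+\|\pa_xn_{\ell,h}\|_2\lesssim\D^{1/2}\qquad(\ell\ge1,\ h\in\R).
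\end{equation}
Next let
\begin{multline*}
\Delta_{\ell,h}(x,x')\triangleq\iint K_\ell(x-y)K_\ell(x'-y')\\
\times\bigl|u(y+h)\overline{u(y'+h)}-u(y)\overline{u(y')}\bigr|^2dy\,dy'.
\end{multline*}
The last factor is $|\delta_h\rho_{y-y'}(y')|^2$. Integrating it, and then expanding the square, we obtain
\begin{gather}
\int_0^T\!\!\int\Delta_{\ell,h}(x,x-r)\,dx\,dt\le d(h)^2\qquad(r\in\R),\label{De1}\\
\Delta_{\ell,h}(x,x')=n_\ell(x+h)n_\ell(x'+h)+n_\ell(x)n_\ell(x')-2\re n_{\ell,h}(x)\overline{n_{\ell,h}(x')}.\label{De2}
\end{gather}
For a family $g_h$ write $[g_h]_\eta\triangleq(\int_{|h|\le\eta}|g_h|^2dh)^{1/2}$, and put
\[
e_{\ell,\eta}(x)\triangleq\eta^{-1/2}[\Delta_{\ell,h}(x,x)^{1/2}]_\eta,\qquad e_\ell\triangleq e_{\ell,1},\qquad m_\ell\triangleq[n_{\ell,h}]_1.
\]
By \eqref{De2}, $n_\ell^2\le\Delta_{\ell,h}(x,x)+2|n_{\ell,h}|^2$. We average over $|h|\le\eta$ and apply \eqref{BV} with $\chi=K_\ell(x-\cdot)$. Together with \eqref{De1} and \eqref{d}, this gives a constant $C_0\ge1$ such that
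\begin{equation}\label{point}
n_\ell\le e_{\ell,\eta}+C_0\ep\eta^{-\sigma}\ell^{-1},\qquad\|e_{\ell,\eta}\|_2^2\lesssim\eta^{1-2\sigma}\D
\end{equation}
for all $\ell>0$ and $0<\eta\le1$. In the same way,
\begin{equation}\label{m}
n_\ell\le e_\ell+m_\ell,\qquad m_\ell\lesssim\min(\ep/\ell,n_\ell)\qquad(\ell\ge1).
\end{equation}
From now on we assume $C_0\ep\le1/2$.

\begin{lem}
For $\ell\ge1$, which in \eqref{L4} is a power of $2$, we have
\begin{gather}
\|m_\ell\|_4^4\lesssim\ep^2\D,\label{L4}\\
\|n_\ell\|_2^2\lesssim\D+T\ep^2/\ell,\qquad\|\rho\|_2^2\lesssim\ell^2\D+T\ep^2/\ell.\label{L2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{m}, $m_\ell^4\lesssim\sum_{\ell'\ge\ell}(\ep/\ell')^41_{\{n_\ell>2C_0\ep/\ell'\}}$. On the set indicated, \eqref{point} gives $|n_\ell-n_{\ell'}|+e_{\ell'}\ge C_0\ep/\ell'$. By Chebyshev's inequality,
\[
\|m_\ell\|_4^4\lesssim\ep^2\sum_{\ell'\ge\ell}(\ell')^{-2}\bigl(\|n_\ell-n_{\ell'}\|_2^2+\D\bigr).
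\]
Since $|1-\hat K(\xi)|\lesssim\min(\xi^2,1)$, we have
\[
\sum_{\ell'\ge\ell}(\ell')^{-2}|\hat K(\ell\xi)-\hat K(\ell'\xi)|^2\lesssim\min(\xi^2,1).
\]
So \eqref{L4} follows from \eqref{DF}. Next, by \eqref{BF},
\[
\int m_\ell^2\,dx\le2B(k^0_2,K_\ell*K_\ell)\lesssim\ep^2/\ell.
\]
Now \eqref{L2} follows from \eqref{m}, \eqref{point} and \eqref{avg}.
\end{proof}

\subsection{Nonlinear estimates}
We allow $\mu=\mu(t)$ to be a continuous function with values in $[-1,1]$. We separate small and large amplitudes by writing
\begin{equation}\label{split}
\mu|u|^au=Vu+F,\qquad V\triangleq\mu f(\rho),\qquad f(s)\triangleq\min(s,1)^{a/2}.
\end{equation}
The function $f$ is Lipschitz because $a\ge2$. Also $|F|\le\rho^{q+1/2}1_{\{\rho>1\}}$ because $a\le2q$.

\begin{prop}\label{high}
We have
\[
\iint_{\{\rho>1\}}\rho^{3q/2}\,dx\,dt+\int_0^T\|F(t)\|_{L^q}\,dt\lesssim\D.
\]
\end{prop}

\begin{proof}
Define
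\[
D(t)\triangleq\|\rho-n_1\|_{H^{1/2-\sigma}}^2+\sum_{\ell\le1}\ell^{2\sigma-1}\int\bigl(|\rho-n_\ell|^2+e_{\ell,\ell}^2\bigr)\,dx.
\]
By Jensen's inequality and \eqref{De1}, $\|\rho-n_\ell\|_2^2+\|e_{\ell,\ell}\|_2^2\lesssim\int K_\ell(h)d(h)^2dh$. Moreover,
\[
\sum_{\ell\le1}\ell^{2\sigma-1}K_\ell(h)\lesssim\min(|h|^{2\sigma-2},|h|^{-4}).
\]
The definition of $\D$, \eqref{d} and \eqref{DF} therefore give $\int_0^TD\,dt\lesssim\D$.

For $\ell\le1$, \eqref{point} with $\eta=\ell$ shows that
\begin{equation}\label{big}
\rho\le2|\rho-n_\ell|+2e_{\ell,\ell}\qquad\text{on }\{\rho>\ell^{-1-\sigma}\}.
\end{equation}
Let $s_0=3q/2$. Since $(1+\sigma)(s_0-2)=1-2\sigma$, we have at each time
\begin{equation}\label{s0}
\int_{\{\rho>1\}}\rho^{s_0}dx\lesssim\sum_{\ell\le1}\ell^{2\sigma-1}\int_{\{\rho>\ell^{-1-\sigma}\}}\rho^2\,dx\lesssim D(t).
\end{equation}
This proves the first bound.

Let $s_1=1/\sigma$. We have $H^{1/2-\sigma}\subset L^{s_1}$. Also $\|e_1\|_{L^{s_1}_x}\lesssim\|e_1\|_{L^2_x}$, because $e_1(x)\sim e_1(x')$ for $|x-x'|\le1$. So \eqref{big} with $\ell=1$ gives
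\begin{equation}\label{s1}
\int_{\{\rho>1\}}\rho^{s_1}dx\lesssim D(t)^{s_1/2}.
\end{equation}
Put $\vartheta=2(q-1)(2-q)/(3q-4)$. Then $0<\vartheta\le1$, since $3/2\le q<2$, and
\[
(1-\vartheta)s_0+\vartheta s_1=q(q+\tfrac12),\qquad1-\vartheta+\vartheta s_1/2=q.
\]
H\"older's inequality between \eqref{s0} and \eqref{s1} yields $\|F(t)\|_{L^q}^q\lesssim D(t)^q$. This proves the second bound.
\end{proof}

We turn to the potential $V$. For $(k,\psi)=(k^0_\eta,1)$ or $(k^1_\eta,\psi_r)$, let $R_h\triangleq\psi*\rho_h$ and
\[
N(k,\psi)\triangleq\re\int_0^T\!\!\iint(-i)k(h)\,(\delta_hV)\,\rho_h\overline{R_h}\,dx\,dh\,dt.
\]
Put $\Lambda(T)=1$ if $\A>3$, and $\Lambda(T)=\log(e+T)$ if $\A=3$. Put $\M=0$ if $\mu\ge0$ on $[0,T]$, and $\M=\iint m_1^{2+a/2}dx\,dt$ otherwise.

\begin{prop}\label{low}
For $0<\eta\le1$ and $r\in\R$,
\begin{align*}
|N(k^0_\eta,1)|&\le C\eta^{1-\sigma}\bigl(\ep\Lambda(T)\D+\ep^3\bigr),\\
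-N(k^1_\eta,\psi_r)&\le C\eta^{1-\sigma}\bigl(\ep\Lambda(T)\D+\ep^3+\M\bigr).
\end{align*}
\end{prop}

\begin{proof}
In both cases $|k|\le1_{|h|\le\eta}$. The derivative $\pa_xR_h$ is $0$ in the first case and $\rho_h(\cdot-r)$ in the second. By \eqref{BV},
\begin{equation}\label{R}
[R_h(t,x)]_\eta\lesssim\eta^{1/2-\sigma}\ep\qquad\text{for all }(t,x)\text{ and all }\eta\le1.
\end{equation}

\textbf{Step 1}. We first average all factors at unit scale. Let
\[
V_0=\mu f(n_1),\qquad V_1=V-V_0,\qquad\rho_h^\sharp=\rho_h-n_{1,h},\qquad\tilde R_h=K*R_h.
\]
By \eqref{avg},
\[
\|V_1\|_2+\|\pa_xV_0\|_2\lesssim\D^{1/2},\qquad\|[\rho_h^\sharp]_\eta\|_2\lesssim\eta^{1/2}\D^{1/2}.
\]
We claim that, up to an error $O(\eta^{1-\sigma}\ep\D)$, the quantity $N(k,\psi)$ equals
\begin{equation}\label{N0}
\re\int_0^T\!\!\iint(-i)hk(h)\,(\pa_xV_0)\,n_{1,h}\overline{\tilde R_h}\,dx\,dh\,dt.
\end{equation}

Consider the part of $N$ that contains $\rho_h^\sharp$. For $|h|\le1$,
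\[
|\delta_hV(x)|\le|V_1(x+h)|+|V_1(x)|+\int_{-1}^1|\pa_xV_0(x+y)|\,dy.
\]
For the last two terms we apply the Cauchy--Schwarz inequality in $h$, use \eqref{R}, and apply it again in $(t,x)$. This gives $O(\eta^{1-\sigma}\ep\D)$. The first term is treated in the same way after the substitution $x\mapsto x-h$, since $R_h(x-h)=\overline{R_{-h}(x)}$.

The remaining part pairs $\delta_hV$ with $Y_h\triangleq n_{1,h}\overline{R_h}$. For every $z\in\R$, \eqref{m} and \eqref{L4} give
\begin{equation}\label{prod}
\Bigl\|\int_{|h|\le1}|n_{1,h}|\,|\rho_h(\cdot-z)|\,dh\Bigr\|_2
\le\bigl\|m_1\cdot\bigl([\rho_h^\sharp]_1+m_1\bigr)(\cdot-z)\bigr\|_2\lesssim\ep\D^{1/2}.
\end{equation}
Let $\Theta\triangleq\int_{|h|\le1}|\pa_xY_h|\,dh$. By \eqref{prod}, \eqref{avg} and \eqref{R}, $\|\Theta\|_2\lesssim\ep\D^{1/2}$. Now
\[
\int(\delta_hV-h\pa_xV_0)Y_h\,dx=\int V_1\,\delta_{-h}Y_h\,dx+\int_0^h\!\!\int(\pa_xV_0)\,\delta_{-y}Y_h\,dx\,dy.
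\]
For $|h|\le\eta$, both differences of $Y_h$ are bounded by $\int_{-\eta}^\eta|\pa_xY_h(x+y')|\,dy'$. So these terms contribute $O(\eta\D^{1/2}\|\Theta\|_2)=O(\eta\ep\D)$. Finally,
\[
|R_h-\tilde R_h|\lesssim\int\jb z^{-3}|\pa_xR_h(\cdot-z)|\,dz.
\]
By \eqref{prod}, replacing $R_h$ by $\tilde R_h$ costs $O(\eta\ep\D)$. This proves the claim.

\textbf{Step 2}. We write $n_{1,h}\pa_xf(n_1)$ as a derivative plus integrable errors. Let
\[
P(s)\triangleq\int_0^s\tau f'(\tau)\,d\tau,\qquad P_\ell\triangleq P(n_\ell),\qquad\theta_\ell\triangleq\frac{n_{\ell,h}}{n_\ell},\qquad b_\ell\triangleq\min(n_\ell,1).
\]
Then $n_{1,h}\pa_xf(n_1)=\theta_1\pa_xP_1$. We have $0\le P'(s)\lesssim s\min(s,1)^\nu$ and $0\le P_\ell\lesssim n_\ell b_\ell^{a/2}\le n_\ell^2$. Let $L\ge1$ be the least power of $2$ with $L^2\ge T$. The product rule and telescoping give
\begin{equation}\label{tele}
\begin{split}
\theta_1\pa_xP_1={}&\pa_x(P_1\theta_1)-\sum_{1\le\ell<L}\pa_x\bigl(P_{2\ell}(\theta_\ell-\theta_{2\ell})\bigr)\\
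&+\sum_{1\le\ell<L}E_\ell-P_L\pa_x\theta_L,
\end{split}
\end{equation}
where $E_\ell\triangleq(\theta_\ell-\theta_{2\ell})\pa_xP_{2\ell}-(P_\ell-P_{2\ell})\pa_x\theta_\ell$.

We need two observations. First, let $G$ be a kernel with $|G|\lesssim K_\ell$, and freeze $\theta=\theta_\ell(x)$. By the Cauchy--Schwarz inequality and \eqref{De2},
\begin{align*}
|G*(\rho_h-\theta\rho)(x)|^2&\lesssim n_\ell(x)\int K_\ell(x-y)|u(y+h)-\theta u(y)|^2dy\\
&=n_\ell(x)n_\ell(x+h)-|n_{\ell,h}(x)|^2\le\Delta_{\ell,h}(x,x).
\end{align*}
Taking $G=K_{2\ell}$ and $G=\ell K_\ell'$, we obtain
\begin{equation}\label{theta}
n_\ell[\theta_\ell-\theta_{2\ell}]_1+\ell n_\ell[\pa_x\theta_\ell]_1\lesssim\min(e_\ell,n_\ell)\qquad(\ell\ge1).
\end{equation}
Second, let $\Omega_\ell\triangleq\{n_\ell>\ell^{-1/2}\}$. By \eqref{point} with $\eta=1/\ell$, we have $n_\ell\le2e_{\ell,1/\ell}$ on $\Omega_\ell$. As $\sigma\le1/3$,
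\begin{equation}\label{Om}
\|n_\ell1_{\Omega_\ell}\|_2\lesssim\ell^{-1/6}\D^{1/2}\qquad(\ell\ge1).
\end{equation}

We insert \eqref{tele} into \eqref{N0}, using $|hk(h)|\le\eta1_{|h|\le1}$ and $[\tilde R_h]_1\lesssim\ep$.

\emph{The terms $E_\ell$.} Let $\Pi_\ell\triangleq|\pa_xn_{2\ell}|+\ell^{-1}|n_\ell-n_{2\ell}|$. By \eqref{theta}, $[E_\ell]_1\lesssim b_\ell^\nu\Pi_\ell e_\ell$. Outside $\Omega_\ell$ we use $b_\ell^\nu\le\ell^{-\nu/2}$ and the bound $\|\Pi_\ell\|_2\lesssim\D^{1/2}$ from \eqref{avg}. On $\Omega_\ell$ we use $\Pi_\ell\lesssim n_\ell$ and \eqref{Om}. The contribution is $O(\eta\ep\ell^{-\nu/6}\D)$.

\emph{The term $P_L\pa_x\theta_L$.} By \eqref{theta} and \eqref{L2}, its contribution is at most
\[
C\eta\ep L^{-1}\|n_L\|_2^2\lesssim\eta\ep(\D+\ep^2).
\]

\emph{The derivative terms.} We integrate by parts. This is legitimate because the differentiated functions lie in $W^{1,1}(\R)$, while $\tilde R_h$ is bounded and Lipschitz. If $\psi=1$, these terms vanish. If $\psi=\psi_r$, then $\pa_x\tilde R_h=n_{1,h}(\cdot-r)$. By \eqref{theta}, the $\ell$-th term of the sum contributes at most
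\[
C\eta\|e_\ell\|_2\,\|b_\ell^{a/2}m_1(\cdot-r)\|_2.
\]
We have $b_\ell^{a/2}\le\ell^{-\nu/2}(m_\ell+e_\ell)+n_\ell1_{\Omega_\ell}$ and $m_1\lesssim\ep$. By \eqref{L4} and \eqref{Om}, the contribution is again $O(\eta\ep\ell^{-\nu/6}\D)$.

Since $\sum_{1\le\ell<L}\ell^{-\nu/6}\lesssim\Lambda(T)$, the first inequality is proved. For the second, only $\pa_x(P_1\theta_1)$ remains.

\textbf{Step 3}. Since $ihk^1_\eta(h)=|h|1_{|h|<\eta}$, the remaining contribution is
\begin{equation}\label{press}
\int_0^T\mu(t)\int_{|h|<\eta}|h|\int\frac{P_1}{n_1}(x)\,\re\bigl(n_{1,h}(x)\overline{n_{1,h}(x-r)}\bigr)\,dx\,dh\,dt.
\end{equation}
Suppose that $\mu\ge0$. Let $g(t,x)$ be the integral over $|h|\le1$ of the negative part of $\re(n_{1,h}(x)\overline{n_{1,h}(x-r)})$. By \eqref{De2}, this negative part is at most $\frac12\Delta_{1,h}(x,x-r)$, so $\|g\|_1\lesssim\D$. Also $g\le m_1\,m_1(\cdot-r)\lesssim\ep^2$, and hence $\|g\|_2\lesssim\ep\D^{1/2}$. Therefore \eqref{press} is at least
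\[
-C\eta\iint(m_1+e_1)g\,dx\,dt\ge-C\eta\ep\D.
\]
For general $\mu$ we use $P_1/n_1\lesssim m_1^{a/2}+e_1$. By H\"older's inequality and \eqref{L4}, the modulus of \eqref{press} is at most
\[
C\eta\iint(m_1^{a/2}+e_1)\,m_1\,m_1(\cdot-r)\,dx\,dt\lesssim\eta(\M+\ep\D).\qedhere
\]
\end{proof}

\section{Proof of the main results}
\subsection{A key a priori estimate}
Because of \eqref{PC}, we consider \eqref{NLS} with a smooth real coefficient $\mu(t)$ on a compact interval. The classical $L^2$ theory \cite{Ts,Caz} uses only Strichartz estimates and conservation of mass, and it applies unchanged. Each $\phi\in L^2$ has a unique solution in $C_tL^2\cap L^4_tL^\infty_x$, which we call the $L^2$ solution. It depends continuously on $\phi$ and lies in $L^{3q}_{t,x}$. If $\phi\in H^2$, it lies in $C_tH^2\cap C^1_tL^2$.

\begin{thm}\label{key}
There is $c>0$ with the following property. Let $\mu\in C^\infty([0,T];[-1,1])$, and let $u$ be an $L^2$ solution with
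\[
Q(u(0))<\ep^2/4,\qquad\ep\Lambda(T)\le c.
\]
If $\mu$ takes negative values, assume also that
\begin{equation}\label{Tcond}
\Lambda(T)\,T\ep^{1+3/\sigma_c}\le c.
\end{equation}
Then $Q(u(t))\le\ep^2$ on $[0,T]$, and
\begin{equation}\label{keybd}
\int_0^T\!\!\int\min(|u|^8,|u|^{3q})\,dx\,dt\lesssim1,\qquad\|u\|_{3q}^{3q}\lesssim1+T.
\end{equation}
\end{thm}

When $\mu\ge0$ and $\A>3$, the hypotheses do not involve $T$.

\subsection{Proof of Theorem \ref{key}}
By approximation and Fatou's lemma we may assume $u(0)\in H^2\setminus\{0\}$. The hypotheses persist when $T$ is decreased. By continuity, it therefore suffices to assume \eqref{boot} and to prove $Q(u(T))\le\ep^2/2$ and \eqref{keybd}.

\textbf{Step 1}. The forms $B(k^0_\eta,1)$ and $B(k^1_\eta,\psi_r)$ are bounded real quartic forms on $L^2$. We differentiate them along $u_t=iu_{xx}-iVu-iF$, taking the three terms in turn.

The term $iu_{xx}$ contributes $i(2\pa_x\pa_r-\pa_x^2)\rho_r$ to $\pa_t\rho_r$, and hence $-2\xi\pa_r|\hat\rho_r|^2$ to $\pa_t|\hat\rho_r|^2$. By \eqref{BF}, it contributes nothing to $\frac d{dt}B(k^0_\eta,1)$. To $\frac d{dt}B(k^1_\eta,\psi_r)$ it contributes
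\[
\frac1{2\pi}\int4(1-\cos\eta\xi)|\hat\rho_r(\xi)|^2d\xi=2\|\delta_\eta\rho_r\|_{L^2_x}^2.
\]

The term $-iVu$ contributes $-i(\delta_hV)\rho_h$ to $\pa_t\rho_h$. We insert this in the two factors of \eqref{B}, and use $\overline{k^1_\eta}=-k^1_\eta$ and $\psi_r(-x)=-\psi_{-r}(x)$. After integration in time, the contributions are $2N(k^0_\eta,1)$ and $N(k^1_\eta,\psi_r)+N(k^1_\eta,\psi_{-r})$, respectively.

The term $-iF$ contributes $S_r\triangleq-iF(\cdot+r)\bar u+iu(\cdot+r)\bar F$ to $\pa_t\rho_r$. By \eqref{BF}, its total contribution to either form is at most
\[
H(\eta)\triangleq\int_0^T\!\!\iint\bigl(\tilde k^0_\eta+|\tilde k^1_\eta|\bigr)|\hat S_r||\hat\rho_r|\,d\xi\,dr\,dt.
\]
By \eqref{symb}, \eqref{mixed}, \eqref{HLS} and Proposition \ref{high},
\[
\int H\,d\gamma\lesssim\int_0^TQ(u)^{3/4}Q(F)^{1/4}dt\lesssim\ep^{3/2}\D.
\]

\textbf{Step 2}. We integrate the identity for $B(k^0_\eta,1)$ against $d\gamma$. Since $\int\eta^{1-\sigma}d\gamma<\infty$, Proposition \ref{low} gives
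\begin{equation}\label{Qinc}
Q(u(T))\le\ep^2/4+C\bigl(\ep\Lambda(T)\D+\ep^3\bigr).
\end{equation}
The identity for $B(k^1_\eta,\psi_r)$ gives, after taking the supremum in $r$,
\begin{align*}
2d(\eta)^2\le{}&\sum_{t\in\{0,T\}}\iint|\tilde k^1_\eta||\hat\rho_r(t)|^2d\xi\,dr+H(\eta)\\
&+C\eta^{1-\sigma}\bigl(\ep\Lambda(T)\D+\ep^3+\M\bigr).
\end{align*}
Integrating against $d\gamma$ and using \eqref{symb}, we find $\D\lesssim\ep^2+\ep\Lambda(T)\D+\M$. If $c$ is small, it follows that
\begin{equation}\label{Dbd}
\D\lesssim\ep^2+\M.
\end{equation}

\textbf{Step 3}. If $\mu\ge0$, then $\M=0$ and $\D\lesssim\ep^2$. Otherwise let $\ell=\delta\ep^{-1/\sigma_c}$, where $\delta>0$ is a small constant. We take $c$ small enough, depending on $\delta$, that $\ell\ge1$. We have $\|m_1\|_2\lesssim\|\rho\|_2$ and $\ell^{2-a/2}\ep^{a/2}=\delta^{2-a/2}$. By H\"older's inequality, \eqref{L2} and \eqref{L4},
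\[
\M\lesssim\bigl(\ell^2\D+T\ep^2/\ell\bigr)^{1-a/4}(\ep^2\D)^{a/4}\le\delta^{2-a/2}\bigl(\D+T\ep^2\ell^{-3}\bigr).
\]
For small $\delta$, \eqref{Dbd} then gives $\D\lesssim\ep^2+T\ep^{2+3/\sigma_c}$.

In both cases the hypotheses imply $\Lambda(T)\D\lesssim c\ep$. So \eqref{Qinc} yields $Q(u(T))\le\ep^2/2$ for small $c$. Finally, \eqref{m} gives $\min(\rho,1)^4\lesssim|\rho-n_1|^2+e_1^2+m_1^4$, and clearly $\min(\rho,1)^{3q/2}\le\rho^2$. Hence \eqref{keybd} follows from \eqref{avg}, \eqref{point}, \eqref{L4}, \eqref{L2} and Proposition \ref{high}.\qed

\subsection{Proof of Theorems \ref{main} and \ref{second}}
Scaling removes the smallness assumption in Theorem \ref{key}. For $q=\min(p,p')$, condition \eqref{foc} is equivalent to
\begin{equation}\label{foc2}
(\sigma_c-\sigma)(1+3/\sigma_c)\ge2.
\end{equation}

\begin{prop}\label{unif}
Let $\mu\in C^\infty([0,T];\R)$, and assume that $\mu\ge0$ or that \eqref{foc2} holds. Then every $\phi\in\hat L^q$ has a neighborhood $\mathcal O$ in $\hat L^q$ such that the $L^2$ solutions with data in $\mathcal O\cap L^2$ are uniformly bounded in $L^{3q}([0,T]\times\R)$.
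\end{prop}

\begin{proof}
Multiplying $u$ by a constant, we may assume $|\mu|\le1$. The function $u_\lambda(t,x)=\lambda^{2/a}u(\lambda^2t,\lambda x)$ solves the equation with coefficient $\mu(\lambda^2t)$ on $[0,T/\lambda^2]$. Let $\phi_\lambda=\lambda^{2/a}\phi(\lambda\cdot)$. Then
\[
Q(\phi_\lambda)\sim\lambda^{2(\sigma_c-\sigma)}\iint\frac{|\hat\phi(\xi)|^2|\hat\phi(\xi')|^2}{(\lambda^{-2}+|\xi-\xi'|^2)^\sigma}\,d\xi\,d\xi'.
\]
By the Hardy--Littlewood--Sobolev inequality and dominated convergence, the integral tends to $0$ as $\lambda\to0$. So we may choose $\ep_\lambda=o(\lambda^{\sigma_c-\sigma})$ with $Q(\phi_\lambda)<\ep_\lambda^2/4$.

We check the conditions of Theorem \ref{key} for $\ep_\lambda$ and $T/\lambda^2$. If $\A>3$, then $\Lambda=1$ and $\ep_\lambda\to0$, and \eqref{foc2} implies $\lambda^{-2}\ep_\lambda^{1+3/\sigma_c}\to0$. If $\A=3$, then $\sigma_c=1$. Both $\ep_\lambda$ and $\lambda^{-2}\ep_\lambda^4$ are then $O(\lambda^{2/3})$, which absorbs the logarithm. So the conditions hold for some small $\lambda$, which we fix. The set $\mathcal O=\{\tilde\phi\,|\,Q(\tilde\phi_\lambda)<\ep_\lambda^2/4\}$ is open in $\hat L^q$, and \eqref{keybd} gives the required bound.
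\end{proof}

We now prove the theorems. The case $p=2$ follows from the $L^2$ theory and Corollary \ref{diff}. Otherwise $q=\min(p,p')$ satisfies our standing assumption, and $E\in\{\hat L^q,L^q,L^{q'}\}$. Fix $\phi\in E$ and $T>0$. We claim that the $L^2$ solutions with data in some $E$-neighborhood of $\phi$ are uniformly bounded in $L^{3q}([0,T]\times\R)$.

For $E=\hat L^q$ and $E=L^q$ this is Proposition \ref{unif}. Let $E=L^{q'}$. For small $\delta>0$, Lemma \ref{lin} provides $0<t_0<\min(1,T)$ and a neighborhood of $\phi$ in which
\[
\|U(t)\tilde\phi\|_{L^{3q}([0,t_0]\times\R)}\le\delta.
\]
By Lemma \ref{lin}, \eqref{pot} and a continuity argument, the corresponding $L^2$ solutions satisfy $\|\tilde u\|_{L^{3q}([0,t_0]\times\R)}\le2\delta$. The transform $\tilde v$ of $\tilde u$ under \eqref{PC} is an $L^2$ solution of
\[
iv_s+v_{yy}=\mu|s|^{a/2-2}|v|^av,\qquad-1/t_0\le s\le-1/T.
\]
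By Corollary \ref{diff} and \eqref{PCnorm}, the map $\tilde\phi\mapsto\tilde v(-1/t_0)$ is Lipschitz from the $L^{q'}$ norm to the $\hat L^q$ norm. So it has a limit in $\hat L^q$ as $\tilde\phi\to\phi$. Proposition \ref{unif}, applied at this limit, bounds $\tilde v$ in $L^{3q}$ uniformly for $\tilde\phi$ near $\phi$. By \eqref{PCnorm}, this bounds $\tilde u$ in $L^{3q}([t_0,T]\times\R)$. The claim is proved.

By the claim and Corollary \ref{diff}, the solution map is Lipschitz into $Z_E([0,T])$ on a dense subset of a neighborhood of $\phi$. It therefore extends to a Lipschitz map on that neighborhood. The limits solve \eqref{IE}, by Lemma \ref{lin} and \eqref{pot}. Uniqueness in $L^{3q}$ follows from Corollary \ref{diff}.

Finally, let $\mu=1$, $\A>3$ and $\phi\in\hat L^q$. Then the choice of $\lambda$ in Proposition \ref{unif} does not depend on $T$. The first bound in \eqref{keybd} and Fatou's lemma give \eqref{decay} for $u_\lambda$, and hence for $u$.\qed

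\subsection{Proof of Proposition \ref{sharp}}
Here $q=p_c=a/2$ and $g(x)=e^{-x^2}$. Constants may depend on $T$ and $p$.

(1) Let $t_0=0$ if $p<p_c$, and $t_0=T$ if $p>p_c'$. For small $\delta$ and large $\lambda$, put
\[
\phi=\delta\lambda^{2/a}U(-t_0)[g(\lambda\cdot)],\qquad z=U(t)\phi.
\]
In the two cases, $\|\phi\|_{L^p}$ is comparable to $\delta\lambda^{2/a-1/p}$ and to $\delta\lambda^{2/a-1/p'}$. So it tends to $0$ as $\lambda\to\infty$. Since $|\phi|$ is a Gaussian,
\[
\|\phi\|_{L^p}\|\phi\|_{L^{p'}}\sim\|\phi\|_{L^2}^2\sim\delta^2\lambda^{\sigma_c}.
\]
By \eqref{FS}, $\|z\|_{3q}\lesssim\delta$ and $\|z\|_{3q'}\lesssim\delta\lambda^{\sigma_c}$. Lemma \ref{lin} gives $\|u-z\|_{3q}\lesssim\|u\|_{3q}^{a+1}$, and so $\|u-z\|_{3q}\lesssim\delta^{a+1}$ by continuity. Therefore
\begin{align*}
|\langle\Phi(\phi)-\phi,\phi\rangle|=\Bigl|\int_0^T\!\!\int|u|^au\bar z\Bigr|
&\ge\int_0^T\!\!\int|z|^{a+2}-C\delta^{2a+1}\|z\|_{3q'}\\
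&\ge(c\delta^{a+2}-C\delta^{2a+2})\lambda^{\sigma_c}.
\end{align*}
We fix $\delta$ small and divide by $\|\phi\|_{L^{p'}}$ to obtain the assertion.

(2) Let $w$ be the solution with $w(0)=g(\cdot/R)$, $R\ge1$. Conservation of mass and energy gives $\|w\|_{L^2}^2+\|w\|_{L^{a+2}}^{a+2}\lesssim R$. Put
\[
Y(t)\triangleq\|(x+2it\pa_x)w\|_{L^2}^2+\frac{8t^2}{a+2}\|w\|_{L^{a+2}}^{a+2}.
\]
The pseudo-conformal identity \cite[Section 7.2]{Caz} states that $Y'=\frac{4(4-a)}{a+2}\,t\|w\|_{L^{a+2}}^{a+2}$. Hence $Y(R)\lesssim R^3$ and $Y'\le(2-a/2)Y/t$. It follows that $\|w(\tau)\|_{L^{a+2}}^{a+2}\lesssim R^{1+a/2}\tau^{-a/2}$ for $\tau\ge R$. We interpolate with the mass and use $w(-\tau)=\overline{w(\tau)}$ to get
\[
\|w(-\tau)\|_{L^p}\lesssim R^{1/2}\tau^{1/p-1/2}\qquad(2\le p\le a+2,\ \tau\ge R).
\]
Let $u(t,x)=\lambda^{2/a}w(\lambda^2(t-T),\lambda x)$ and $\beta=1/p'-2/a\in(0,1/2)$. For $\lambda\ge R$ and $R$ large, the last bound and the explicit free evolution of a Gaussian give
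\[
\|u(0)\|_{L^p}\lesssim\lambda^{-\beta}R^{1/2},\qquad\|U(-T)u(T)\|_{L^p}\sim\lambda^{-\beta}R^{1/p'}.
\]
Choose $\lambda=R^{b/\beta}$ with $1/2<b<1/p'$, and let $R\to\infty$.\qed

\end{document}
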